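\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\tr}{tr}

\title{Milnor Invariants and Satellites of Infinite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hedden and Pinz\'on-Caicedo conjectured that a non-constant satellite operator has infinite rank in the smooth concordance group. We prove this for every pattern which, together with its axis, forms a link with a non-zero Milnor invariant of any length. The proof uses $SO(N)$ instantons with a spectral boundary condition. For winding number zero patterns with a non-zero linking number in some prime-fold branched cover, which include all patterns in their main theorem, we also prove their stronger conjecture that the multiples of a single knot have image of infinite rank.
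\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal C$ be the group of smooth concordance classes of oriented knots in $S^3$. A knot $P\subset S^1\times D^2$, called a \emph{pattern}, can be tied into any knot $K$, and the resulting satellites $P(K)$ define a map $P:\mathcal C\to\mathcal C$. The \emph{rank} of a set of knots is the rank of the subgroup of $\mathcal C$ that it generates, and the rank of $P$ is the rank of its image. A pattern is recorded by the link $P(U)\cup\eta$, where $U$ is the unknot and $\eta=\{*\}\times\partial D^2$ is the \emph{axis}. The linking number of this link is the \emph{winding number} of $P$. This paper concerns two conjectures of Hedden and Pinz\'on-Caicedo.

\begin{conj}[{\cite[Conjecture 2]{HPC}}]\label{c1}
A satellite operator which is not constant has infinite rank.
\end{conj}

\begin{conj}[{\cite[Conjecture 4]{HPC}}]\label{c2}
If $P$ has winding number zero and is not constant, then $\{P(nK)\}_{n\in\Z}$ has infinite rank for some knot $K$.
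\end{conj}

Signatures settle Conjecture \ref{c1} when the winding number is non-zero \cite[Proposition 8]{HPC}. When it is zero and $q$ is a prime power, the Seifert framed axis has $q$ framed lifts to the cyclic branched cover $\Sigma_q(P(U))$. Let $\Lambda_q$ be the matrix of their rational linking numbers. The main theorem of \cite{HPC}, which extends work of Hedden and Kirk \cite{HK}, says that $P$ has infinite rank if the diagonal of $\Lambda_2$ is non-zero.

Other criteria have appeared since. Daemi, Imori, Sato, Scaduto and Taniguchi \cite{DISST}, building on \cite{NST}, treat patterns with $P(U)$ unknotted for which some satellite is already detected by singular instanton homology. It suffices, for instance, that $P(K)$ be quasi-positive and not slice for some $K$ that can be unknotted by changing positive crossings. Related examples are in \cite{So}. Cha and Kim \cite{CK} treat patterns whose axis has non-zero Blanchfield self-pairing, together with their iterates.

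The winding number is the first of Milnor's invariants \cite{Mil} of $P(U)\cup\eta$. Our main theorem says that any of the others will do as well. Let $J_n$ be the genus one two-bridge knot obtained from one of the Borromean rings by $1/n$ surgery on the other two. Thus $J_1$ is the right-handed trefoil.

\begin{theorem}\label{main}
If $P(U)\cup\eta$ has a non-zero Milnor invariant, then $P:\mathcal C\to\mathcal C$ has infinite rank. If moreover the winding number is zero, then $\{P(J_n)\}_{n\neq0}$ has infinite rank.
\end{theorem}

The hypothesis holds if any entry of any $\Lambda_q$ is non-zero, if the Blanchfield self-pairing of $\eta$ is non-zero, or if the two-variable Alexander polynomial of $P(U)\cup\eta$ is non-zero. It also holds for some unknotted patterns for which every $\Lambda_q$ vanishes. It involves no positivity assumption and no restriction on the knot $P(U)$. The theorem does not settle Conjecture \ref{c1} in full. What remains are the patterns all of whose Milnor invariants vanish, such as boundary links. Some of these, notably certain iterated patterns, are covered by \cite{DISST,CK}.

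Less is known about Conjecture \ref{c2}. Dai, Hedden, Mallick and Stoffregen \cite{DHMS} prove it, with a wide choice of $K$, for patterns of proper rational unknotting number one that satisfy a linking number condition. Livingston \cite{Liv} gives examples in the topological category. Our second theorem needs only a linking number.

\begin{theorem}\label{expand}
Let $P$ have winding number zero, and suppose that $\Lambda_p\ne0$ for some prime $p$. Then $\{P(nK)\}_{n\in\Z}$ has infinite rank for every alternating knot $K$ with non-zero signature, and in particular for the trefoil.
\end{theorem}

So Conjecture \ref{c2} holds under the hypothesis of the main theorem of \cite{HPC}. It also follows that none of these operators is a homomorphism; compare \cite{LMP}.

As in the work of Furuta \cite{Fur} and Fintushel--Stern \cite{FS} on which \cite{HK,HPC} rely, Theorem \ref{main} comes from instantons whose energy is too small for compactness to fail. Their arguments start from a reducible instanton on a non-trivial bundle. We work on the trivial bundle and force an instanton to exist by moving its boundary condition, in a direction supplied by a Milnor invariant. Taking $SO(N)$ with $N$ large lets us see Milnor invariants of every length. The argument also shows that the $1/n$ surgeries on an algebraically split link with a non-zero Milnor invariant have infinite rank in the $\Z/2$--homology cobordism group $\Theta_{\Z/2}$ (Theorem \ref{surgery}). Theorem \ref{expand} has a separate proof, based on the equivariant Seiberg--Witten theory of Baraglia and Hekmati.

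\medskip
\textbf{Outline:} Section \ref{sec:top} describes branched covers of satellites as surgeries, and constructs the connections and cobordisms that we need. Section \ref{sec:inst} proves an existence theorem for instantons. Section \ref{sec:proof} combines these to prove Theorem \ref{main}, and Section \ref{sec:exp} proves Theorem \ref{expand}. Section \ref{sec:ex} compares the hypotheses and gives examples.

\section{Topological Preliminaries and Constructions}\label{sec:top}

Let $\gamma$ be a framed link in a $3$--manifold $Y$. We write $Y(\gamma;K)$ for the result of \emph{infection} by $K$: a tubular neighborhood of each component is replaced by the exterior of $K$, with the meridian and longitude of $K$ glued to the framed longitude and meridian of the component. If $P$ has winding number zero and $\tilde\eta=\eta_1\cup\dots\cup\eta_q$ is the preimage of the axis in $Y=\Sigma_q(P(U))$, then, as in \cite[Proposition 9]{HPC},
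\begin{equation}\label{infect}
\Sigma_q(P(K))=Y(\tilde\eta;K).
\end{equation}

A link $L$ in a $\Z/2$--homology sphere $Y$ is \emph{algebraically split} if its components are null-homologous and have pairwise linking number zero. We write $Y_r(L)$ for $r$--surgery on every component. For a group $G$ with lower central series $G_k$, let $\gr G=\bigoplus G_k/G_{k+1}$.

\begin{definition}
Let $L\subset Y$ be algebraically split, and let $\Phi$ be the free group on a set of meridians, one for each component. We call $L$ \emph{essential} if the map $\gr\Phi\to\gr\pi_1(Y_0(L))$ is not injective.
\end{definition}

This map is determined by its degree one part, so the choice of meridians does not matter. For $Y=S^3$ the condition says that $L$ has a non-zero Milnor invariant; compare \cite{CGO}. The next proposition is a variant of the fact that Bing doubling preserves this property \cite{Coc}.

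\begin{prop}\label{cover}
Let $P$ have winding number zero, and suppose that $P(U)\cup\eta$ has a non-zero Milnor invariant. Then there are a power $q$ of $2$ and an essential link $L\subset Y=\Sigma_q(P(U))$ such that $\Sigma_q(P(J_n))=Y_{1/n}(L)$ for all $n\ne0$.
\end{prop}

\begin{proof}
Let $\pi$ be the group of $P(U)\cup\eta$, let $\mu$ be a meridian of $P(U)$, and let $\ell$ be the longitude of $\eta$. Suppose the first non-zero Milnor invariants have length $k+1$. By \cite{Mil}, $\pi/\pi_{k+1}$ is free nilpotent. A non-zero invariant involves both components, so cyclic symmetry gives $\ell\notin\pi_{k+1}$. Free nilpotent groups are residually finite $2$--groups. Hence there is a homomorphism $\varphi$ from $\pi$ to a finite $2$--group with $\varphi(\ell)\neq1$. Choose a power $q\geq 2$ of $2$ with $\varphi(\mu)^q=1$. Then $\varphi$ induces a homomorphism on
\[G=\pi_1(Y\setminus\tilde\eta)=\ker\big(\pi/\langle\!\langle\mu^q\rangle\!\rangle\to\Z/q\big).\]
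So the framed longitude $\ell_1$ of $\eta_1$ is non-trivial in the pro-$2$ completion $\widehat G$.

Let $L$ be the union of the Bing doubles of the framed curves $\eta_i$. It is algebraically split, and $\Sigma_q(P(J_n))=Y_{1/n}(L)$ by \eqref{infect}. In $Y_0(L)$ the neighborhood of $\eta_i$ is replaced by the product of a punctured torus and a circle. The two meridians $a_i,b_i$ of the Bing double are the standard generators for the punctured torus, the meridian of $\eta_i$ is $[a_i,b_i]$, and $\ell_i$ is the circle factor. Put $\Pi=\pi_1(Y_0(L))$.

Suppose that $\gr\Phi\to\gr\Pi$ is injective. After localizing at $2$ it is surjective in degree one, since $H_1(Y)$ has odd order, and hence it is surjective in all degrees. Therefore $\widehat\Phi\to\widehat\Pi$ is an isomorphism. Let $\Psi$ be the free group on meridians $y_i$ of the $\eta_i$, and consider
\[\widehat\Psi\longrightarrow\widehat G\longrightarrow\widehat\Pi=\widehat\Phi,\qquad y_i\longmapsto[a_i,b_i].\]
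The first map is onto, because it is onto on $H_1(-;\Z/2)$. The composite is injective. Indeed, on Magnus expansions it is a substitution $Y_i\mapsto A_iB_i-B_iA_i+\cdots$, under which the coefficient of a lowest order monomial $Y_{i_1}\cdots Y_{i_r}$ reappears as the coefficient of $A_{i_1}B_{i_1}\cdots A_{i_r}B_{i_r}$. Thus $\widehat G\to\widehat\Phi$ is injective, and $\ell_1\neq1$ in $\widehat\Phi$.

However, $\ell_1$ commutes with $a_1$ and $b_1$. The lowest order part of the Magnus expansion of $\ell_1-1$ therefore commutes with $A_1$ and $B_1$. If it has degree $r\geq1$, it is a multiple of both $A_1^r$ and $B_1^r$, and so it is zero. This is a contradiction.
\end{proof}

All connections below are on the trivial $SO(N)$ bundle, and we regard them as $\so(N)$--valued $1$--forms. Matrices carry the Frobenius norm, so $\langle a,b\rangle=-\tr(ab)$ on $\so(N)$. On a closed oriented $3$--manifold set
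\[\cs(b)=\int\big\langle b\wedge(db+\tfrac23\, b\wedge b)\big\rangle\in\R.\]
We will use the identity
\begin{equation}\label{csexp}
\cs(B+v)=\cs(B)+\cs(v)+2\int\langle F_B\wedge v\rangle+2\int\langle B\wedge (v\wedge v)\rangle.
\end{equation}
Identify a neighborhood of each component of $L$ with $S^1\times D$ by the Seifert framing, where $D\subset\mathbb C$ is the unit disk. We call these neighborhoods the \emph{tubes}. The next proposition uses the standard Kuranishi model at the trivial connection.

\begin{prop}\label{almostflat}
Let $L\subset Y$ be essential. There are $N\geq3$, $k\geq2$, $c\neq0$, and smooth $SO(N)$ connections $B_s$ on $Y$, defined for small $s>0$, such that
\begin{enumerate}
\item $B_s=O(s)$ in $C^1$, and on each tube $B_s$ is pulled back from $D$;
\item $F_{B_s}=O(s^k)$ uniformly outside the tubes;
\item $\cs(B_s)=c\,s^{k+1}+O(s^{k+2})$.
\end{enumerate}
\end{prop}

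\begin{proof}
Choose a metric on $M=Y_0(L)$, write $\Delta^{-1}$ for its Green operator, and work in a Sobolev norm of high order. For a small harmonic $\so(N)$--valued $1$--form $\xi$, the implicit function theorem gives a smooth solution $b=b(\xi)$ of
\[b=\xi-d^*\Delta^{-1}(b\wedge b)\]
which is real analytic in $\xi$. Its curvature $F$ has no exact part. By the Bianchi identity $F=HF-d^*\Delta^{-1}[b,F]$, where $HF$ is the harmonic part. Thus $\|F\|\leq C\|HF\|$ for small $\xi$. Put $f(\xi)=\cs(b(\xi))$. Since $d^*F=0$, we have $df_\xi(\xi')=2\int\langle HF\wedge\xi'\rangle$. Hence
\begin{equation}\label{grad}
\|F_{b(\xi)}\|\leq C\,|df_\xi|.
\end{equation}

We claim that $f\not\equiv0$ for some $N$. As $L$ is essential, there is a word $w\in\Phi_r\setminus\Phi_{r+1}$ which maps into $\pi_1(M)_{r+1}$. Let $\bar w\neq0$ be the corresponding Lie polynomial of degree $r$, and take $N=2r+2$. Suppose $f\equiv0$. Let $\xi$ have arbitrary periods $\xi_1,\xi_2,\ldots\in\so(N)$ on the meridians. By \eqref{grad}, $b(s\xi)$ is flat for small $s$. Its holonomy along $w$ is $1\pm s^r\bar w(\xi_1,\xi_2,\dots)+O(s^{r+1})$. This holonomy is also $1+O(s^{r+1})$, because $w\in\pi_1(M)_{r+1}$. So $\bar w$ vanishes identically on $\so(N)$, and hence on $\mathfrak{gl}(r+1,\mathbb C)\subset\so(N)\otimes\mathbb C$. But if $x_{i_1}\cdots x_{i_r}$ occurs in the associative expansion of $\bar w$, then substituting the sums of elementary matrices $x_i=\sum_{j:\,i_j=i}E_{j,j+1}$ produces its coefficient as the $(1,r+1)$ entry. This proves the claim.

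Let $k+1$ be the order of vanishing of $f$ at $0$. Since $\xi$ is closed, $k\geq2$. Choose $\xi$ on which the leading term of $f$ takes a value $c\neq0$, and put $b_s=b(s\xi)$. Then $b_s=O(s)$, $F_{b_s}=O(s^k)$ and $\cs(b_s)=c\,s^{k+1}+O(s^{k+2})$.

It remains to move $b_s$ from $M$ to $Y$. Slightly enlarge each surgery solid torus of $M$, and let $\rho$ be its projection to its core. Radial parallel transport from the core is $1+O(s)$, so it extends to a gauge transformation of $M$ of the same form. This does not change $\cs$. In the new gauge, $b_s-\rho^*\beta_s$ is a radial integral of the curvature, where $\beta_s$ is the restriction of $b_s$ to the core. This difference is therefore $O(s^k)$. Cutting it off, we may assume that $b_s=\rho^*\beta_s$ near the original solid torus. The curvature is still $O(s^k)$, and by \eqref{csexp} the value of $\cs$ changes by $O(s^{2k})=O(s^{k+2})$.

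Near the boundary of a tube, $\rho$ is the angular coordinate of $D$. We can thus extend $b_s$ from the exterior of $L$ over the tube by $\beta_s$ times a radial cutoff function on $D$. Call the result $B_s$. The Chern--Simons integrand vanishes for a form pulled back from a curve or a surface, so $\cs(B_s)=\cs(b_s)$.
\end{proof}

For $n>0$, the manifold $Y_{1/n}(L)$ is $+1$ surgery on $n$ parallel copies of each component of $L$. Let $W_n$ be the trace of these surgeries, with its orientation reversed. It is a negative definite cobordism from $Y_{1/n}(L)$ to $Y$, built from $2$--handles. For a connection $a$ on $Y$, let $\Hol_z(a)$ be the holonomy around the circle $S^1\times\{z\}$ of a tube, and set
\[h(a)=\sum_{\text{tubes}}\int_D|\Hol_z(a)-1|\,dz,\]
where $dz$ is area measure. This function is Lipschitz for the $L^1$ norm, so it extends continuously to $L^1$ connections. The next estimate is in the spirit of extremal length. It is the only place where we use that $n$ is large.

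\begin{prop}\label{pinch}
Fix $N$, a metric on $Y$, and $\epsilon>0$. For all sufficiently large $n$ there is a metric on $W_n$, equal to the product metric near $Y$, such that $h(A|_Y)\leq\epsilon$ for every $L^3_1$ connection $A$ on $W_n$ with $\|F_A\|_{L^2}\leq1$.
\end{prop}

\begin{proof}
By density we may assume that $A$ is smooth. We use the standard bound $|\Hol_{u(\partial D)}(A)-1|\leq\int_D|u^*F_A|$ for a smooth map $u$ of a disk, and its analogue for annuli. It suffices to treat one tube.

Choose embeddings $e_1,\dots,e_n:D\to D$ with disjoint images and constant Jacobian $(1-1/n)/n$. The rest of $D$ has area $\pi/n$. Build $W_n$ from $[0,1]\times Y$ by attaching handles $H_j=D\times D$ to $\{1\}\times Y$, identifying $(\zeta,\zeta'z)\in\partial D\times D$ with $(\zeta,e_j(z))\in S^1\times D$. Here $\zeta'$ is $\zeta$ or $\bar\zeta$, whichever gives the framing $+1$. Add a collar to the new boundary, and choose a metric $g$ which is Euclidean on every handle.

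For $z,w\in D$, the disk
\[u_{z,w}(\zeta)=\big(\zeta,\ \zeta'z+\tfrac12(1-|\zeta|^2)w\big),\qquad\zeta\in D,\]
lies in $H_j$ and has boundary $S^1\times\{e_j(z)\}$. These maps have uniformly bounded derivatives. For each $\zeta$, one of $|\zeta|$ and $\frac12(1-|\zeta|^2)$ is at least $\frac13$. So the second coordinate pushes $dz\,dw$ forward to a measure of uniformly bounded density. Averaging the holonomy bound over $z$ and $w$ gives
\[\int_D|\Hol_{e_j(z)}(A|_{\{1\}\times Y})-1|\,dz\leq C\|F_A\|_{L^2(H_j)},\]
with $C$ independent of $n$ and $j$. The handles are disjoint, so the Cauchy--Schwarz inequality yields
\[\int_D|\Hol_z(A|_{\{1\}\times Y})-1|\,dz\leq\frac Cn\sum_j\|F_A\|_{L^2(H_j)}+\frac{2\pi\sqrt N}{n}\leq\frac{C}{\sqrt n}+\frac{2\pi\sqrt N}{n}.\]
Thus $h(A|_{\{1\}\times Y})\le\epsilon/2$ for large $n$.

Now fix such an $n$ and discard $[0,1-T)\times Y$. On $[1-T,1]\times Y$, interpolate by a cutoff function between the product metric near $1-T$ and $g$ near $1$. This does not affect the handles. The interpolated metrics are comparable to the product metric uniformly in $T$. The annuli $[1-T,1]\times S^1\times\{z\}$ show that the values of $h$ at the two ends differ by at most
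\[C_n\int_{[1-T,1]\times Y}|F_A|\leq C_n'\sqrt T.\]
This is less than $\epsilon/2$ for small $T$.
\end{proof}

\section{Instantons with a Prescribed Boundary Condition}\label{sec:inst}

For an oriented Riemannian rational homology sphere $Y$, let $V(Y)$ be the $L^2_{1/2}$ closure of the sum of the positive eigenspaces of $*d$ on $\so(N)$--valued $1$--forms. Its elements are coclosed, and
\[\|v\|^2=\int_Y\langle v\wedge dv\rangle\]
defines a norm on $V(Y)$ which is equivalent to the $L^2_{1/2}$ norm. Since $L^2_{1/2}\subset L^3$,
\begin{equation}\label{positive}
\cs(v)\geq\tfrac12\|v\|^2\quad\text{for all sufficiently small }v\in V(Y).
\end{equation}
Boundaries are oriented by the outward normal first convention, and restriction of a form means pullback. An anti-self-dual (ASD) connection on a compact $4$--manifold $Z$ then satisfies
\begin{equation}\label{energy}
\|F_A\|_{L^2}^2=-\cs(A|_{\partial Z}).
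\end{equation}

\begin{theorem}\label{exist}
Fix $N\geq3$ and a finite set $\mathcal Y$ of oriented Riemannian rational homology spheres. For every sufficiently small $\delta>0$ there is $\beta>0$ with the following property.

Let $Z$ be a compact connected oriented Riemannian $4$--manifold with $H_1(Z;\Z/2)=0$ and $b^+(Z)=0$. Suppose that the metric is a product near the boundary, and that each of the boundary components $Y_0,\dots,Y_r$ is a copy of a member of $\mathcal Y$. Let $B$ be a smooth connection on $Y_0$ with $\|B\|_{C^1}\leq\beta$. Then there are an $L^3_1$ ASD connection $A$ on $Z$ and $v\in V(Y_0)$ such that
\[A|_{Y_0}=B+v,\qquad\|v\|\leq\delta,\qquad\|F_A\|_{L^2}\leq\delta,\qquad\cs(B+v)\leq0.\]
\end{theorem}

The point is that $\delta$ and $\beta$ do not depend on $Z$, on its metric, or on $r$. The boundary condition is of the kind introduced in \cite{APS}. Its linearization is the one in Khandhawit's double Coulomb slice \cite{Kha}, and the point of view is close to Lipyanskiy's semi-infinite cycles \cite{Lip}.

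For $t\in[0,1]$, let $\mathcal A_t$ be the space of $L^3_1$ connections $A$ on $Z$ such that
\[A|_{Y_0}=tB+v_0,\qquad A|_{Y_j}=v_j\quad(j\geq1),\qquad v_j\in V(Y_j),\quad\|v_j\|<\delta.\]
Let $\mathcal G$ be the group of $L^3_2$ maps $Z\to SO(N)$ which equal $1$ on $Y_0$ and are constant on each other $Y_j$. These maps are continuous, and $\mathcal G$ acts freely on $\mathcal A_t$. Write $\mathfrak G$ for its Lie algebra, and $\mathcal T$ for the space of $L^3_1$ forms $a$ with $a|_{Y_j}\in V(Y_j)$ for all $j$. In this section $C$ denotes constants depending only on $\mathcal Y$ and $N$, while $C_Z$ may also depend on $Z$.

\begin{lemma}\label{linear}
The sequence
\[0\to\mathfrak G\xrightarrow{\ d\ }\mathcal T\xrightarrow{\ d^+\ }L^3(\Lambda^+\otimes\so(N))\to0\]
is split exact, and $\|a\|_{L^3_1}\leq C_Z(\|d^+a\|_{L^3}+\|d^*a\|_{L^3}+\|a\|_{L^3})$ for $a\in\mathcal T$.
\end{lemma}

\begin{proof}
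If $a\in\mathcal T$ and $d^+a=0$, then Stokes' theorem gives $-\|da\|_{L^2}^2=\sum_j\|a|_{Y_j}\|^2$. So $da=0$ and $a|_{\partial Z}=0$. As $b_1(Z)=0$, it follows that $a\in d\mathfrak G$.

For surjectivity, attach $[0,\infty)\times\partial Z$ to $Z$, and extend a given $L^3$ self-dual form $\omega$ by zero. On the resulting manifold, the Laplacian on self-dual forms is self-adjoint and Fredholm because $b_1(\partial Z)=0$. It has no $L^2$ kernel because $b^+(Z)=0$ \cite[Proposition 4.9]{APS}. Hence $\omega=d^+a$ for some $a\in L^2_1$, and $a$ is locally $L^3_1$ by elliptic regularity. Let $v(\tau)$ be the coclosed part of $a|_{\{\tau\}\times\partial Z}$. On the cylinder, the equation $d^+a=0$ says that $\dot v=-*dv$ and that $a-v$ is closed. Since $v$ is square integrable, $v(0)$ lies in $\bigoplus V(Y_j)$. Write $a-v=d\phi$ on $[0,1]\times\partial Z$, with $\phi\in L^3_2$, and extend $\phi$ over $Z$. Then $a-d\phi\in\mathcal T$ is a preimage of $\omega$.

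Finally, let $\mathfrak G_0\subset\mathfrak G$ consist of the functions vanishing on $\partial Z$. It has finite codimension. Solving the Dirichlet problem gives $\mathcal T=d\mathfrak G_0\oplus(\mathcal T\cap\ker d^*)$. On the second summand $d^+$ is onto with finite dimensional kernel. The splitting and the estimate follow.
\end{proof}

The operators $d_A$ and $d_A^+$ are compact perturbations of $d$ and $d^+$. So the usual slice argument makes the spaces $\mathcal B_t=\mathcal A_t/\mathcal G$ a family of Banach manifolds, on which $F^+$ is a Fredholm section of index zero. The trivial connection $\theta\in\mathcal B_0$ is a transverse zero. Let $\mathcal S_t\subset\mathcal B_t$ be the zero set.

Take $\delta\le1$ so small that \eqref{positive} holds for $\|v\|\leq\delta$ on each member of $\mathcal Y$. By \eqref{csexp} we can choose $\beta\leq\delta$ so that $|\cs(tB+v_0)-\cs(v_0)|\leq\delta^2/8$. By \eqref{energy}, every $[A]\in\mathcal S_t$ then satisfies
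\begin{equation}\label{apriori}
\|F_A\|^2_{L^2}+\tfrac12\sum_j\|v_j\|^2\leq\delta^2/8\qquad\text{and}\qquad\cs(tB+v_0)\leq0.
\end{equation}
In particular $\|v_j\|\leq\delta/2$. For $t=0$ the bound $\delta^2/8$ can be replaced by $0$, so $\mathcal S_0$ consists of flat connections with $A|_{\partial Z}=0$.

\begin{lemma}\label{compact}
If $\delta$ is small enough in terms of $\mathcal Y$ and $N$, then $\bigcup_t\{t\}\times\mathcal S_t$ is compact.
\end{lemma}

\begin{proof}
We first bound the curvature in $L^3$. Let $[A]\in\mathcal S_t$. After a gauge transformation equal to $1$ on $\partial Z$, the normal component of $A$ vanishes along $\partial Z$. Put $E_i=[0,i]\times\partial Z$ and $\tilde v(\tau)=e^{-\tau*d}(v_0,\dots,v_r)$. Then $d^+\tilde v=0$, and $\tilde v$ has bounded derivatives of all orders for $\tau\geq1$. On each component of $E_2$ its $L^2_1$ norm, and hence its $L^4$ norm, is at most $C\delta$. It lies in $L^3_1$, because it solves Laplace's equation with boundary value the trace of an $L^3_1$ form. We may therefore extend $A$ by $tB+\tilde v$ to an $L^3_1$ connection $\hat A$ on $Z\cup E_2$, where $B$ is taken to be zero on $Y_1,\dots,Y_r$. Write $F$ for the curvature of $\hat A$, and let $x=\|\tilde v\|_{L^3_1(E_1)}$.

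H\"older's inequality and the embedding $L^3_1\subset L^{12}$ give $\|\hat A\wedge\hat A\|_{L^3(E_2)}\leq C\delta x+C_Z$. Consequently
\begin{equation}\label{e1}
\|F^+\|_{L^3(Z\cup E_2)}\leq C\delta x+C_Z.
\end{equation}
On each slice $\tilde v(\tau)$ is coclosed, $b_1(\partial Z)=0$, and $\partial_\tau\tilde v=-*d\tilde v(\tau)$. The elliptic estimate on the slices gives
\begin{equation}\label{e2}
x\leq C\|d\tilde v\|_{L^3(E_1)}\leq C\|F\|_{L^3(E_1)}+C\delta x+C_Z.
\end{equation}

Cover $Z\cup E_1$ by balls so small that their doubles are nearly Euclidean after rescaling. We can arrange that the doubles overlap with universally bounded multiplicity. On each double, $\|F\|_{L^2}\leq C\delta$. By Uhlenbeck's theorem \cite{Uhl}, $\hat A$ is gauge equivalent there to an $L^3_1$ form $\alpha$ with $d^*\alpha=0$ and $\|\alpha\|_{L^4}\leq C\delta$. For a cutoff function $\chi$ equal to $1$ on the smaller ball, the scale invariant elliptic estimate for $d^*\oplus d^+$ gives
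\[\|\nabla(\chi\alpha)\|_{L^3}\leq C\|F^+\|_{L^3}+C\|\alpha\|_{L^4}\|\chi\alpha\|_{L^{12}}+C_Z.\]
For small $\delta$ the middle term is absorbed on the left, by the Sobolev inequality. Summing cubes over the cover, we obtain
\begin{equation}\label{e3}
\|F\|_{L^3(Z\cup E_1)}\leq C\|F^+\|_{L^3(Z\cup E_2)}+C_Z.
\end{equation}
The size and number of the balls affect only $C_Z$. Together \eqref{e1}--\eqref{e3} give $x\leq C\delta x+C_Z$. If $C\delta\leq\frac12$, then $x$ and $\|F\|_{L^3(Z\cup E_1)}$ are bounded by $C_Z$.

Now take a sequence $[A_i]\in\mathcal S_{t_i}$ with $t_i\to t$. We pass to subsequences without comment. By Uhlenbeck's weak compactness theorem \cite{Uhl,Weh}, the $L^3$ curvature bound gives $L^3_2$ gauge transformations $u_i$ of $Z\cup E_1$ with $u_i^*\hat A_i$ bounded in $L^3_1$. On $E_1$ the $\hat A_i$ are also bounded, so there the $u_i$ are bounded in $L^3_2$ and converge uniformly. Thus $u_iu_{i_0}^{-1}=\exp\psi_i$ on $E_1$ for a large fixed $i_0$, with $\psi_i$ bounded in $L^3_2$. Extend the $\psi_i$ boundedly over $Z$. The transformations $u_iu_{i_0}^{-1}\exp(-\psi_i)$ restrict to elements of $\mathcal G$. After applying them, the $A_i$ are bounded in $L^3_1(Z)$. They converge weakly in $L^3_1$, and strongly in $L^6$, to an ASD connection $A$. By \eqref{apriori}, $A\in\mathcal A_t$.

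To make the convergence strong, solve $d^*d\phi_i=-d^*(A_i-A)$ with $\phi_i|_{\partial Z}=0$. Then $\phi_i\to0$ weakly in $L^3_2$, hence strongly in $C^0$ and $L^6_1$. It follows that $A_i'=\exp(\phi_i)^*A_i$ differs from $A_i+d\phi_i$ by a term tending to zero in $L^3_1$. So $d^*(A_i'-A)\to0$ in $L^3$. Also $A_i'\to A$ in $L^6$, so the ASD equation gives $d^+(A'_i-A)\to0$ in $L^3$. Let $\tilde B$ be a smooth extension of $B$ over $Z$. Lemma \ref{linear}, applied to $A_i'-A-(t_i-t)\tilde B$, shows that $A_i'\to A$ in $L^3_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
By Lemma \ref{compact}, the section $F^+$ over $\mathcal B_t$ has a mod $2$ Euler number which is independent of $t$. (The space $L^3_1$ has $C^2$ cutoff functions, which suffice for this.) We show that the number is $1$ for $t=0$. Then $\mathcal S_1$ is non-empty, and \eqref{apriori} gives the theorem.

Let $\Gamma\cong(\Z/2)^{N-1}$ be the group of diagonal matrices in $SO(N)$. It acts on $\mathcal B_0$ by conjugation, and $F^+$ is equivariant. Suppose $[A]\in\mathcal S_0$ is fixed. Then the holonomy of the flat connection $A$, based at a point of $Y_0$, commutes with $\Gamma$. Since $N\geq3$ it lies in $\Gamma$, and since $H_1(Z;\Z/2)=0$ it is trivial. So $A=u^{-1}du$ with $u=1$ at the base point, and $u\in\mathcal G$ because $A|_{\partial Z}=0$. Hence $\theta$ is the only fixed zero. It is transverse and contributes $1$. It remains to see that the compact set $\mathcal S'=\mathcal S_0\setminus\{\theta\}$ contributes $0$.

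Near $\mathcal S'$, choose a finite dimensional $\Gamma$--invariant space $E$ of sections which spans the cokernels along $\mathcal S'$. Near $\mathcal S'\times\{0\}$, the pairs $([A],e)$ with $F_A^+=e([A])$ form a $\Gamma$--manifold $M$ of dimension $\dim E$. The contribution of $\mathcal S'$ is the mod $2$ degree over $0$ of the projection $M\to E$. With $\Z/2$ coefficients, this degree is the image of the pulled back equivariant Thom class of $E$ under the $H^*(B\Gamma)$--linear integration map
\[H^*_\Gamma(M,M\setminus\mathcal S')\to H^{*-\dim E}(B\Gamma).\]
We now use the usual localization argument. After shrinking, $M$ is covered by finitely many invariant open sets, each of which maps equivariantly to $\Gamma/\Gamma'$ for a proper subgroup $\Gamma'$. On each of these sets a non-zero class of $H^1(B\Gamma)$ vanishes. The product of these classes vanishes in $H^*_\Gamma(M)$, so it annihilates the degree. Since $H^*(B\Gamma)$ is a polynomial ring, the degree is zero.
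\end{proof}

\section{Proof of the Main Result}\label{sec:proof}

We first prove the corresponding statement for surgeries.

\begin{theorem}\label{surgery}
Let $L$ be an essential link in a $\Z/2$--homology sphere $Y$. There is a choice of sign such that, for every finitely generated subgroup $H\subset\Theta_{\Z/2}$, the manifold $Y_{\pm1/n}(L)$ has infinite order in $\Theta_{\Z/2}/H$ for all sufficiently large $n$.
\end{theorem}

\begin{proof}
Take $N,k,c$ and $B_s$ from Proposition \ref{almostflat}. Reversing the orientation of $Y$ changes the sign of $c$, and $(-Y)_{1/n}(L)=-Y_{-1/n}(L)$. So we may assume that $c>0$ and prove the claim for the sign $+$.

Fix a metric on $Y$. We begin by showing that, for small $s>0$ and for $v\in V(Y)$ in the range of \eqref{positive},
\begin{equation}\label{key}
h(B_s+v)\leq s^{k+1}\quad\Longrightarrow\quad\cs(B_s+v)>0.
\end{equation}
Write $\oint_z$ for the integral over the circle $S^1\times\{z\}$ in a tube. The form $B_s$ restricts to zero on this circle, so $\Hol_z(B_s+v)=\Hol_z(v)$. Iterating the integral equation for parallel transport once gives
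\[\Big|\oint_zv\Big|\leq|\Hol_z(v)-1|+\Big(\oint_z|v|\Big)^2.\]
On a tube, $F_{B_s}$ is $O(s)$ and is pulled back from $D$. So the integral of $\langle F_{B_s}\wedge v\rangle$ over the tube is bounded by $Cs\int_D|\oint_zv|\,dz$. Elsewhere $F_{B_s}=O(s^k)$. Therefore
\[\Big|\int_Y\langle F_{B_s}\wedge v\rangle\Big|\leq Cs\,h(B_s+v)+Cs\|v\|^2+Cs^k\|v\|.\]
If $h(B_s+v)\leq s^{k+1}$ and $s$ is small, then \eqref{csexp} and \eqref{positive} give
\begin{align*}
\cs(B_s+v)&\geq c\,s^{k+1}-Cs^{k+2}+(\tfrac12-Cs)\|v\|^2-Cs^k\|v\|\\
&\geq c\,s^{k+1}-Cs^{k+2}-C^2s^{2k}.
\end{align*}
Since $k\geq2$, this is positive for small $s$, which proves \eqref{key}.

Let $M_1,\dots,M_m$ generate $H$, and fix metrics on them. Choose $\delta\le1$ and $\beta$ as in Theorem \ref{exist} for $\mathcal Y=\{Y,\pm M_1,\dots,\pm M_m\}$, with $\delta$ in the range of \eqref{positive}. Next choose $s$ so small that \eqref{key} holds and $\|B_s\|_{C^1}\leq\beta$. Finally let $n$ be large enough for Proposition \ref{pinch} to apply with $\epsilon=s^{k+1}$.

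Suppose that $a[Y_{1/n}(L)]\in H$ for some $a>0$. Then a connected sum of $a$ copies of $Y_{1/n}(L)$ and some copies of the $\pm M_j$ bounds a $\Z/2$--homology ball. Attach $3$--handles to turn the connected sum into a disjoint union, and glue a copy of $W_n$ to each copy of $Y_{1/n}(L)$. The resulting manifold $Z$ has $H_1(Z;\Z/2)=0$ and $b^+(Z)=0$, and its boundary components belong to $\mathcal Y$. Give one copy of $W_n$ the metric of Proposition \ref{pinch}, and let $Y_0$ be its boundary component $Y$. Extend this metric over $Z$ so that it is the given product metric near each boundary component.

Theorem \ref{exist} provides a connection $A$ with $A|_{Y_0}=B_s+v$, $\|v\|\leq\delta$, $\|F_A\|_{L^2}\leq1$ and $\cs(B_s+v)\leq0$. Proposition \ref{pinch} gives $h(B_s+v)\leq s^{k+1}$. This contradicts \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Patterns with non-zero winding number have infinite rank by \cite[Proposition 8]{HPC}. If the winding number is zero, take $q$ and $L\subset Y$ from Proposition \ref{cover}. Since $q$ is a power of $2$, the branched cover defines a homomorphism $\Sigma_q:\mathcal C\to\Theta_{\Z/2}$, and it sends $P(J_n)$ to $Y_{1/n}(L)$. By Theorem \ref{surgery} we can choose $n_1,n_2,\dots$ recursively so that each $Y_{1/n_i}(L)$ has infinite order modulo its predecessors. The knots $P(J_{n_i})$ are then linearly independent in $\mathcal C$.
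\end{proof}

\section{Rank Expansion}\label{sec:exp}

Fix a prime $p$. In this section Floer homology has coefficients in $\F=\Z/p$. The cover $\Sigma_p(K)$ has a canonical spin$^c$ structure $\mathfrak s_0$, and the correction term $d_p(K)=d(\Sigma_p(K),\mathfrak s_0)$ defines a homomorphism $\mathcal C\to\Q$ \cite{MO,Jab}. We first show that this single homomorphism can detect infinite rank. Let $o(K)$ be the least integer $o\geq0$ such that $U^o$ annihilates $HF_{\rm red}(\Sigma_p(K),\mathfrak s_0)$.

\begin{prop}\label{torsion}
Every knot satisfies $|d_p(K)|\leq(p-1)(4\,o(K)+1)\,g_4(K)$.
\end{prop}

\begin{proof}
We use the following results of Baraglia and Hekmati \cite{BH1,Bar}, which are collected in \cite[Sections 2 and 3.1]{BH2}. Put $G=\Z/p$. Let $\mathcal H$ and $\mathcal H_G$ be the ordinary and $G$--equivariant Seiberg--Witten--Floer cohomology of $(\Sigma_p(K),\mathfrak s_0)$. Both are graded $\F[U]$--modules, with $\deg U=2$.
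\begin{itemize}
\item $\mathcal H$ is isomorphic to Heegaard Floer cohomology. So its torsion submodule $\mathcal H_{\rm red}$ is killed by $U^{o}$, where $o=o(K)$, and $\mathcal H/\mathcal H_{\rm red}\cong\F[U]$ is generated in degree $d_p(K)$.
\item There is a spectral sequence of $\F[U]$--modules with $E_2^{i,j}=H^i(G;\mathcal H^j)$ which converges to $\mathcal H_G$. Let $\mathcal F_i$ be the filtration. By the localization theorem, once $U$ is inverted the sequence degenerates and $\mathcal H_G$ becomes $H^*(BG)[U^{\pm1}]$, filtered by degree in $H^*(BG)$.
\item Let $\sigma^{(p)}$ be the sum of the Tristram--Levine signatures of $K$ at the non-trivial $p$th roots of unity. If $e\geq(p-1)g_4(K)-\sigma^{(p)}/2$ is even, there is $x\in\mathcal H_G$ of degree $e-\sigma^{(p)}/4$ whose localization has filtration exactly $e$. This is their formula $\delta_j^{(p)}(K)=-\sigma^{(p)}/2$, with $j=e$ for $p=2$ and $j=e/2$ for odd $p$.
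\end{itemize}

The module $H^i(G;\mathcal H/\mathcal H_{\rm red})$ is torsion free. So the torsion of $E_2$ comes from $H^*(G;\mathcal H_{\rm red})$ and is killed by $U^o$. All differentials have torsion image. Hence the torsion of $E_\infty$ is a subquotient of the torsion of $E_2$, and it too is killed by $U^o$.

Since $|\sigma^{(p)}|\leq2(p-1)g_4(K)$, we may take $e=2(p-1)g_4(K)$. If $U^mx\in\mathcal F_i$ with $i<e$, then its class in $E_\infty^{i,*}$ is torsion, so $U^{m+o}x\in\mathcal F_{i+1}$. Thus $U^{oe}x$ lies in $\mathcal F_e$ and defines a non-torsion class in $E_\infty^{e,j}$, where $j=2oe-\sigma^{(p)}/4$. So $\mathcal H^j$ contains a non-torsion element, and
\[d_p(K)\leq j\leq(p-1)(4o+1)g_4(K).\]
Apply the same argument to $-K$, noting that $o(-K)=o(K)$ by duality.
\end{proof}

\begin{cor}\label{unbounded}
A set of knots on which $g_4$ is bounded and $d_p$ is unbounded has infinite rank.
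\end{cor}

\begin{proof}
Suppose the set has a finite maximal independent subset $K_1,\dots,K_m$, and let $o$ be an upper bound for the $o(K_i)$. For any $K$ in the set, some multiple $aK$ with $a>0$ is concordant to a connected sum $K'$ of copies of the $\pm K_i$. The K\"unneth formula gives $o(K')\leq o$, and $g_4(K')\leq a\,g_4(K)$. Applying Proposition \ref{torsion} to $K'$ and dividing by $a$ gives $|d_p(K)|\leq(p-1)(4o+1)g_4(K)$. So $d_p$ is bounded on the set.
\end{proof}

It remains to show that $d_p(P(nK))$ is unbounded. Lidman, Miller and Pinz\'on-Caicedo \cite{LMP} obtain large correction terms from linking numbers under sign conditions. Lemma \ref{string} below lets us avoid such conditions. For a rational homology sphere $Y$, let $\bar d(Y)$ be the maximum of $d(Y,\mathfrak s)$ over all spin$^c$ structures.

\begin{lemma}\label{handles}
Let $Y$ be a rational homology sphere.
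\begin{enumerate}
\item If $Y'$ is $+1$ surgery on a null-homologous knot in $Y$, then $\bar d(Y')\leq\bar d(Y)$.
\item Let $\gamma\subset Y$ be a framed $m$--component link with linking matrix $\Lambda$. Let $r\neq0$ be a rational number such that $\Lambda+r^{-1}I$ is negative definite, and let $Y'$ be $1/r$ surgery, relative to the framing, on a parallel copy of $\gamma$. Then there is a constant $C$ such that, for all knots $K$ and $R$,
\[\bar d\big(Y(\gamma;K\#R)\big)\leq\bar d\big(Y'(\gamma;K)\big)+m\,\bar d\big(S^3_r(R)\big)+C.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Along a negative definite spin$^c$ cobordism between rational homology spheres, $d$ increases by at least $(c_1^2+b_2)/4$ \cite{OS1}. For (1), use the reversed trace, over which every spin$^c$ structure extends with $c_1^2=-1$.

For (2), regard $Y(\gamma;K\#R)$ as infected by $K$ along $\gamma$ and by $R$ along the parallel copy. Write $r=a/b$. On the boundary of each of the $m$ exteriors of $R$, attach a $2$--handle along the curve of slope $r$, with the torus framing. This is the cobordism of \cite[Proposition 11]{HPC}, applied $m$ times. By the computation given there, its outgoing boundary is the connected sum of $Y'(\gamma;K)$ and $m$ copies of $S^3_r(R)$, and the attaching link has linking matrix $a^2\Lambda+abI$. This matrix is negative definite and independent of $K$ and $R$. Every spin$^c$ structure on the incoming boundary extends over the handles. By adding duals of the cocores, we can bound $|c_1^2|$ in terms of this matrix alone.
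\end{proof}

\begin{lemma}\label{string}
Let $\gamma$ be an oriented framed link in a rational homology sphere $Y$. There are $a>0$ and a framed knot $\gamma_0\subset Y$, whose self-linking number is the sum of all entries of the linking matrix of $\gamma$, such that
\[\bar d\big(Y(\gamma;gJ_a)\big)\leq\bar d\big(Y(\gamma_0;gJ_1)\big)\quad\text{for all }g\geq1.\]
\end{lemma}

\begin{proof}
Suppose $\gamma$ has $m$ components. Embed the exterior of the trivial $m$--strand string link in $Y$ so that the meridians of the strands become the oriented framed link $\gamma$. Let $\gamma_0$ be the curve encircling all strands, with the planar framing. It has the stated self-linking number. Replacing this handlebody by the exterior of a zero-framed string link $S$ gives a manifold $Y(S)$. If $S$ has $K$ tied locally into each strand, then $Y(S)=Y(\gamma;K)$. If $S$ consists of $m$ untwisted parallel copies of $K$, then $Y(S)=Y(\gamma_0;K)$.

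Let $S$ consist of $m$ parallel copies of $J_1$. Its strands have disjoint Seifert surfaces, each a standard rectangle with two bands attached. At any crossing of two bands, one of the two crossing circles has the property that $+1$ surgery on it changes the crossing. This also alters the framings of the bands. By such surgeries we put the bands in standard position, with different surfaces split from each other. A $+1$ surgery on a circle around one band lowers its framing by one, so we can then make every framing equal to $-a$ for some $a>0$. The result is the string link with $J_a$ tied into each strand. All the surgery curves miss the Seifert surfaces, so they are null-homologous in the exterior. Now stack $g$ copies of this construction and apply Lemma \ref{handles}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{expand}]
Over any field, an alternating knot $R$ with $\sigma(R)=-2g\leq0$ has $V_i(R)=\max(0,\lceil(g-i)/2\rceil)$ for $i\geq0$ \cite{OS2}. By the surgery formula for correction terms \cite{NW}, this has two consequences. First, $\bar d(S^3_{-1/j}(R))=0$ for all $j>0$ if $\sigma(R)=0$. Second, $\bar d(S^3_r(gJ_1))\to-\infty$ as $g\to\infty$, for any fixed integer $r>0$.

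Mirroring $P$ and $K$ if necessary, we may assume that $\Lambda=\Lambda_p$ has a negative eigenvalue. Replacing $K$ by $-K$ if necessary, we may assume that $\sigma(K)=-2b<0$. Let $Y=\Sigma_p(P(U))$, and let $Y'$ be $-j$ surgery on a parallel copy of $\tilde\eta$. The linking matrix of $\tilde\eta$ in $Y'$ is $\Lambda'=\Lambda-\Lambda(\Lambda-jI)^{-1}\Lambda$. Fix an integer $j>0$ so large that $\Lambda-jI$ is negative definite and $\Lambda'$ still has a negative eigenvalue.

Choose an integer vector $u$ with $u^T\Lambda'u<0$. Let $\gamma\subset Y'$ consist of $|u_i|$ parallel copies of each $\eta_i$, oriented according to the sign of $u_i$, and let $m=\sum|u_i|$. Lemma \ref{string} provides $a$ and a knot $\gamma_0$ with self-linking number $u^T\Lambda'u$. Fix an integer $r>0$ with $u^T\Lambda'u+1/r<0$.

For $n>0$, the knot $nK$ is concordant to $nbJ_a\#R$, where $R=nK\#(-nbJ_a)$ is alternating with signature zero. Suppose $nb\geq mg$. With constants independent of $n$ and $g$, we have
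\begin{align*}
d_p(P(nK))&\leq\bar d\big(Y'(\tilde\eta;nbJ_a)\big)+C
\leq\bar d\big(Y'(\gamma;gJ_a)\big)+C\\
&\leq\bar d\big(Y'(\gamma_0;gJ_1)\big)+C
\leq\bar d\big(S^3_r(gJ_1)\big)+C'.
\end{align*}
The first inequality follows from \eqref{infect} and Lemma \ref{handles}(2) with slope $-1/j$. For the second, distribute the summands $J_a$, which are invertible, among parallel copies of the $\eta_i$. The unused summands are removed by Lemma \ref{handles}(1), since $J_a$ is made from the unknot by null-homologous $+1$ surgeries. The third inequality is Lemma \ref{string}, and the fourth is Lemma \ref{handles}(2) with slope $r$.

Hence $d_p(P(nK))\to-\infty$. A pattern with winding number zero has a Seifert surface in the solid torus, so the knots $P(nK)$ have bounded genus. Corollary \ref{unbounded} completes the proof.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Conditions that imply the hypotheses}
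Let $P$ have winding number zero, and suppose that all Milnor invariants of $P(U)\cup\eta$ vanish. We use the notation of the proof of Proposition \ref{cover}, now with $q$ a power of any prime $p$. The longitude $\ell$ dies in every finite $p$--group quotient of $\pi$. For each $j$, one such quotient is an extension of $\Z/q$ by $H_1(G)\otimes\Z/p^j$. So the lifts of $\ell$ are torsion in $H_1(G)$, which means that $\Lambda_q=0$. Therefore Theorem \ref{main} applies whenever some $\Lambda_q\neq0$, and it contains the main theorem of \cite{HPC}. It also applies whenever the two-variable Alexander polynomial is non-zero, since this polynomial vanishes for links with vanishing Milnor invariants \cite{Hil}.

The self-linking of the framed axis in the infinite cyclic cover of $P(U)$ is a rational function $\lambda(t)$, the Kojima--Yamasaki function \cite{KY}. Its class modulo $\Z[t^{\pm1}]$ is the Blanchfield self-pairing of $\eta$, and its values at the $p$th roots of unity are the eigenvalues of $\Lambda_p$. So the hypothesis of Theorem \ref{expand} is just that $\lambda(t)\neq0$. In particular, both theorems apply when the Blanchfield self-pairing is non-zero.

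\subsection{Unknotted patterns with no linking in any cyclic cover}
Let $U_1\cup U_2$ be the unlink, with meridians $x$ and $y$. Let
\[w=[y,[y,\dots,[y,x]\dots]]\]
contain $j\geq2$ copies of $y$. Consider the pure $3$--braid whose first two strands are straight and whose third strand traces out $w$. Its closure $U_1\cup U_2\cup\gamma$ is Brunnian. After $+1$ surgery on $\gamma$, both $U_1$ and $U_2$ are therefore still unknotted. Let $P$ be the pattern $U_1$ with axis $U_2$. All its satellites have Alexander polynomial one, and so are topologically slice.

The word $w$ lies in the commutator subgroup of the normal closure of $y$. Hence, in any cyclic cover of $S^3$ branched over $U_1$, the lifts of $\gamma$ have linking number zero with the lifts of $U_2$. The surgery thus leaves the linking matrix of the latter unchanged, and $\Lambda_q=0$ for every $q$. The criteria of \cite{HPC} and \cite{CK} do not apply.

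Now exchange the two components, and take the double cover branched over $U_2$. A lift of $\gamma$ has linking numbers $\pm2^{j-1}(1,-1)$ with the lifts of $U_1$, because $(1-t)^j=2^{j-1}(1-t)$ modulo $t^2-1$. Let $Q$ be the resulting $2\times2$ matrix of linking numbers, and let $S$ be the surgery matrix of the lifts of $\gamma$. The matrix $S$ is invertible, and by symmetry $(1,-1)$ is an eigenvector. After surgery the lifts of $U_1$ have linking matrix $-Q^TS^{-1}Q\neq0$. By the previous subsection the link has a non-zero Milnor invariant. This property does not depend on the order of the components, so $P$ has infinite rank by Theorem \ref{main}.

\subsection{The remaining patterns}
The hypothesis of Theorem \ref{main} cannot simply be dropped, since a split link defines a constant operator. Any composite of two winding number zero patterns gives a boundary link, by the argument of \cite[Section 5.3]{HPC}, and our theorems say nothing about it. A good test case is the positive Whitehead double of the negative Whitehead double. Each of its satellites has trivial Alexander polynomial and can be unknotted by a null-homologous twist of either sign. Its prime power branched covers therefore bound definite $4$--manifolds of both signs, and the argument of Section \ref{sec:proof} cannot distinguish these from homology balls. We do not know whether this operator is constant.

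\begin{thebibliography}{DHMS}

\bibitem[APS]{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc. 77 (1975).

\bibitem[Bar]{Bar} D. Baraglia, \emph{Knot concordance invariants from Seiberg--Witten theory and slice genus bounds in 4-manifolds}, Internat. J. Math. (2024).

\bibitem[BH1]{BH1} D. Baraglia and P. Hekmati, \emph{Equivariant Seiberg--Witten--Floer cohomology}, Algebr. Geom. Topol. 24 (2024).

\bibitem[BH2]{BH2} D. Baraglia and P. Hekmati, \emph{Brieskorn spheres, cyclic group actions and the Milnor conjecture}, J. Topol. 17 (2024); arXiv:2208.05143.

\bibitem[CK]{CK} J. C. Cha and T. Kim, \emph{Iterated satellite operators on the knot concordance group}, arXiv:2402.04629.

\bibitem[Coc]{Coc} T. D. Cochran, \emph{Derivatives of links: Milnor's concordance invariants and Massey's products}, Mem. Amer. Math. Soc. 84 (1990).

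\bibitem[CGO]{CGO} T. D. Cochran, A. Gerges and K. Orr, \emph{Dehn surgery equivalence relations on 3-manifolds}, Math. Proc. Cambridge Philos. Soc. 131 (2001).

\bibitem[DISST]{DISST} A. Daemi, H. Imori, K. Sato, C. Scaduto and M. Taniguchi, \emph{Instantons, special cycles, and knot concordance}, arXiv:2209.05400.

\bibitem[DHMS]{DHMS} I. Dai, M. Hedden, A. Mallick and M. Stoffregen, \emph{Rank-expanding satellites, Whitehead doubles, and Heegaard Floer homology}, arXiv:2209.07512.

\bibitem[FS]{FS} R. Fintushel and R. J. Stern, \emph{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. 61 (1990).

\bibitem[Fur]{Fur} M. Furuta, \emph{Homology cobordism group of homology 3-spheres}, Invent. Math. 100 (1990).

\bibitem[HK]{HK} M. Hedden and P. Kirk, \emph{Instantons, concordance, and Whitehead doubling}, J. Differential Geom. 91 (2012).

\bibitem[HPC]{HPC} M. Hedden and J. Pinz\'on-Caicedo, \emph{Satellites of infinite rank in the smooth concordance group}, Invent. Math. 225 (2021); arXiv:1809.04186.

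\bibitem[Hil]{Hil} J. Hillman, \emph{Algebraic invariants of links}, 2nd ed., World Scientific, 2012.

\bibitem[Jab]{Jab} S. Jabuka, \emph{Concordance invariants from higher order covers}, Topology Appl. 159 (2012).

\bibitem[Kha]{Kha} T. Khandhawit, \emph{A new gauge slice for the relative Bauer--Furuta invariants}, Geom. Topol. 19 (2015).

\bibitem[KY]{KY} S. Kojima and M. Yamasaki, \emph{Some new invariants of links}, Invent. Math. 54 (1979).

\bibitem[LMP]{LMP} T. Lidman, A. N. Miller and J. Pinz\'on-Caicedo, \emph{Linking number obstructions to satellite homomorphisms}, arXiv:2207.14198.

\bibitem[Lip]{Lip} M. Lipyanskiy, \emph{A semi-infinite cycle construction of Floer homology}, Ph.D. thesis, MIT, 2008.

\bibitem[Liv]{Liv} C. Livingston, \emph{Rank-expanding satellite operators on the topological knot concordance group}, arXiv:2211.04272.

\bibitem[MO]{MO} C. Manolescu and B. Owens, \emph{A concordance invariant from the Floer homology of double branched covers}, Int. Math. Res. Not. (2007).

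\bibitem[Mil]{Mil} J. Milnor, \emph{Isotopy of links}, in Algebraic geometry and topology, Princeton Univ. Press, 1957.

\bibitem[NW]{NW} Y. Ni and Z. Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine Angew. Math. 706 (2015).

\bibitem[NST]{NST} Y. Nozaki, K. Sato and M. Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. 26 (2024).

\bibitem[OS1]{OS1} P. Ozsv\'ath and Z. Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. 173 (2003).

\bibitem[OS2]{OS2} P. Ozsv\'ath and Z. Szab\'o, \emph{Heegaard Floer homology and alternating knots}, Geom. Topol. 7 (2003).

\bibitem[So]{So} I. So, \emph{Filtered instantons and the concordance of satellites}, arXiv:2507.14350.

\bibitem[Uhl]{Uhl} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).

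\bibitem[Weh]{Weh} K. Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society, 2004.

\end{thebibliography}
\end{document}
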